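\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tor}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\dd}{\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Batchelor Scale for Flows with Finitely Many Forced Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a passive scalar on the 2-dimensional torus, advected by a time-correlated random velocity field with finitely many Fourier modes. Examples are the stationary solution of the Navier--Stokes equation with white-in-time forcing of the four lowest modes, and the stochastic Stokes and Galerkin--Navier--Stokes systems. Translation invariance is not assumed. We prove that the almost-sure dissipation rate satisfies $-C_\varepsilon\kappa^{-\varepsilon}\le\lambda^\kappa\le -c$ for every $\varepsilon>0$ and all small diffusivities $\kappa$. The filamentation length is therefore $\kappa^{1/2+o(1)}$, which is the exponent predicted by Batchelor. If the four lowest modes of the Navier--Stokes equation are forced by random kicks, the factor $\kappa^{-\varepsilon}$ can be removed and the Batchelor scale conjecture holds exactly.
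\end{abstract}

\section{Introduction}

This paper concerns the long-time decay of solutions to the advection-diffusion equation
\begin{equation}\label{eq:scalar}
\partial_t f_t=\kappa\Delta f_t-\{\psi_t,f_t\},\qquad \{\psi,f\}:=\nabla^\perp\psi\cdot\nabla f,
\end{equation}
on $\tor^2=\R^2/(2\pi\Z)^2$. The stream function $\psi_t$ is a random process which has memory and is forced at large scales only. The basic example is the stationary solution of the Navier--Stokes equation
\begin{equation}\label{eq:NS}
\dd\omega_t+\{\psi_t,\omega_t\}\,\dd t=\nu\Delta\omega_t\,\dd t+\sum_{j=1}^4q_j\phi_j\,\dd W^j_t,\qquad \omega_t=\Delta\psi_t,
\end{equation}
where $\nu>0$, $q_j\ne0$, and
\begin{equation}\label{eq:four}
\phi_1=\sin x_1,\qquad\phi_2=\cos x_1,\qquad\phi_3=\sin x_2,\qquad\phi_4=\cos x_2.
\end{equation}
Our main result, Theorem \ref{thm:main}, shows that for this flow, and for a general class of flows with finitely many modes, the decay rate of $f_t$ grows more slowly than every power of $1/\kappa$. This determines the exponent of the filamentation length; see Corollary \ref{cor:length}. For kick forcing we obtain a bound that is uniform in $\kappa$; see Section \ref{sec:kick}. To our knowledge, these are the first lower bounds with the conjectured exponent for a Navier--Stokes flow with finitely many forced modes.

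\subsection{The dissipation rate and the Batchelor scale}

Let $L^2_0$ be the space of mean-free square integrable functions, with respect to normalized Lebesgue measure. Let $\T^\psi_I$ be the solution operator of \eqref{eq:scalar} on $L^2_0$ over a time interval $I$. It is a compact contraction. If $\psi$ is stationary and ergodic, the subadditive ergodic theorem gives a deterministic dissipation rate
\begin{equation}\label{eq:lambda}
\lambda^\kappa:=\lim_{t\to\infty}\frac1t\log\norm{\T^\psi_{[0,t]}}=\lim_{t\to\infty}\frac1t\E\log\norm{\T^\psi_{[0,t]}}\in[-\infty,0].
\end{equation}
By the multiplicative ergodic theorem \cite{Rue82}, this is the decay rate of every initial condition outside a random closed proper subspace. For such initial conditions, the energy identity relates $\lambda^\kappa$ to the filamentation length $\ell(f)=\norm f/\norm{\nabla f}$:
\begin{equation}\label{eq:ell}
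\bar\ell_\kappa:=\Big(\lim_{t\to\infty}\frac1t\int_0^t\ell(f_s)^{-2}\,\dd s\Big)^{-1/2}=\sqrt{\kappa/|\lambda^\kappa|}.
\end{equation}
Batchelor's theory \cite{Bat59} and the simulations of \cite{MD18} predict $\bar\ell_\kappa\sim\sqrt\kappa$. Following \cite{HPRY24,CC25}, we express this as follows.

\begin{conjecture}[Batchelor scale conjecture]\label{conj}
For stochastic fluid models at fixed Reynolds number,
$-\infty<\liminf_{\kappa\to0}\lambda^\kappa\le\limsup_{\kappa\to0}\lambda^\kappa<0$.
\end{conjecture}

\subsection{Degenerate forcing with memory}

The difficult half of Conjecture \ref{conj} is the lower bound. One has to rule out that the high Fourier modes of $f_t$ keep cancelling the low ones. Two mechanisms are known. If every mode of the velocity is forced, the noise returns mass from any frequency to the low modes \cite{HPRY24}. If the velocity is white in time and translation invariant, It\^o's formula shows that the logarithm of the low modes has a drift that is bounded below \cite{CC25,Sta26}. Neither applies to \eqref{eq:NS}.

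We start from the fact that a steady planar flow conserves its own stream function. A sequence of steady flows in suitable directions therefore cannot destroy the low modes of $f_t$, whatever the high modes do. For kick forcing this is essentially the whole proof.

A continuously forced path is never piecewise steady, so we deform it into a piecewise steady one through \emph{complex} paths. The deformation keeps the Lagrangian flow map almost fixed at the times of a grid. As a result the solution operator obeys bounds that lose only a small power of $\kappa$, although the deformation is large. Analytic continuation then carries the lower bound back to the original path.

\section{Finite-mode velocity fields and main results}

Let $\mathcal K\subset\Z^2\setminus\{0\}$ be a finite set containing $(1,0)$ and $(0,1)$, and let $E$ be the real span of $\sin(k\cdot x)$ and $\cos(k\cdot x)$, $k\in\mathcal K$. We write $\Pi$ for the orthogonal projection onto $E$ and $|\cdot|$ for the $L^2$-norm on $E$. The stream function is the stationary solution of
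\begin{equation}\label{eq:SDE}
\dd\psi_t=b(\psi_t)\,\dd t+Q\,\dd W_t .
\end{equation}
Here $W$ is a Brownian motion in $E$, the matrix $Q$ is invertible, and $b:E\to E$ is a polynomial map such that $\ip{b(\psi),\psi}_*\le C-c|\psi|^2$ for some inner product $\ip{\cdot,\cdot}_*$ on $E$. The stationary law is then unique, and $\sup_{[0,1]}|\psi|$ has moments of all orders.

This class contains the Stokes system, $b(\psi)=\nu\Delta\psi$. It also contains every Galerkin truncation of the Navier--Stokes equation with all retained modes forced, $b(\psi)=\nu\Delta\psi-\Delta^{-1}\Pi\{\psi,\Delta\psi\}$, at any viscosity.

The untruncated equation \eqref{eq:NS} is covered by an observation of Marchioro \cite{Mar86}. The quantity
\[
H=\norm\omega^2-\norm{\nabla\psi}^2=\sum_k|k|^2(|k|^2-1)|\widehat\psi_k|^2
\]
is conserved by the nonlinearity and is unaffected by the forcing, so $\dot H\le-2\nu H$. Hence a stationary solution lies in the span $E_1$ of \eqref{eq:four}. The nonlinearity vanishes on $E_1$, and $\psi$ solves \eqref{eq:SDE} with $E=E_1$ and $b(\psi)=-\nu\psi$.

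\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let $\psi$ be the stationary solution of \eqref{eq:SDE}, or of \eqref{eq:NS}.
\begin{enumerate}[(i)]
\item For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
\[
\lambda^\kappa\ge-C_\varepsilon\kappa^{-\varepsilon}\qquad\text{for all }\kappa\in(0,1].
\]
\item We have $\limsup_{\kappa\to0}\lambda^\kappa<0$.
\end{enumerate}
\end{theorem}

Part (i) is the main contribution and is proved in Section \ref{sec:proof}. Bounds of type (ii) are known for many models. We give a short proof in Appendix \ref{app:upper} so that four forced modes are covered. Inserting both parts into \eqref{eq:ell} identifies the Batchelor exponent.

\begin{corollary}\label{cor:length}
For every $\varepsilon>0$ and all small $\kappa$ we have $c_\varepsilon\kappa^{1/2+\varepsilon}\le\bar\ell_\kappa\le C\kappa^{1/2}$.
\end{corollary}

\begin{remark}
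Theorem \ref{thm:main} falls short of Conjecture \ref{conj} by the factor $\kappa^{-\varepsilon}$. It also does not cover the untruncated Navier--Stokes equation with forcing on several shells, whose solution has infinitely many active modes that are not forced.
\end{remark}

\subsection{Kick-forced model}\label{sec:kick}

Replace the noise in \eqref{eq:NS} by kicks, as in \cite{KS12}. At each time $n\tau$, $n\in\Z$, add $\xi_n$ to the stream function, where the $\xi_n$ are i.i.d.\ centered non-degenerate Gaussian elements of $E_1$. As above, the stationary solution lies in $E=E_1$, and it satisfies $\dot\psi=-\nu\psi$ between kicks.

\begin{theorem}\label{thm:kick}
For every $\kappa\ge0$ and every $f_0\in L^2_0$ with $\Pi f_0\ne0$, almost surely
\[
\liminf_{n\to\infty}\frac1{n\tau}\log|\Pi f_{n\tau}|\ge-\Big(\nu+\kappa+\frac1\tau\Big).
\]
Moreover $\limsup_{\kappa\to0}\lambda^\kappa<0$. Thus Conjecture \ref{conj} holds for this flow.
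\end{theorem}

The lower bound does not depend on the size of the kicks. For $\kappa=0$ it shows that the $H^s\to H^{-s}$ mixing rate is at most $\nu+1/\tau$ for every $s$, so this rate does not grow with the regularity. Whether it does is a question raised in \cite{CC25}.

\subsection{Related literature}

The upper bound in Conjecture \ref{conj} was proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS21} for non-degenerately forced Navier--Stokes flows. They also treat Stokes and Galerkin systems with sufficiently many forced low modes.

Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY24} proved $\lambda^\kappa\ge-C\kappa^{-q}$ for every $q>3$, for the 2-dimensional Navier--Stokes equation with power-law forcing of all modes. They name Galerkin truncations and finitely many forced modes as cases which their method excludes. R.~Chemnitz and D.~Chemnitz \cite{CC25} verified the conjecture for the white-in-time velocity field built from the modes \eqref{eq:four}. Stacy \cite{Sta26} extended their lower bound to all translation-invariant white-in-time fields on $\tor^2$ with finitely many modes. He observed that the noise matrix of the low modes becomes skew-symmetric when the stream functions are used as test functions. This is an infinitesimal form of the conservation law used here.

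Several of our tools are classical. Bounding Lyapunov exponents from below by complexifying a parameter goes back to Herman \cite{Her83}. Comparing the scales $t$ and $2t$ to control the convergence in \eqref{eq:lambda} is familiar from Goldstein and Schlag \cite{GS01}. Generating high modes from low ones by Lie brackets is standard in the control of fluids \cite{AS05}. We also use path signatures \cite{FV10}, Stein's method of analytic interpolation, and the Carbery--Wright inequality \cite{CW01}.

\section{Proof of the Main Result}\label{sec:proof}

Constants may depend on $E$, $b$, $Q$ and on fixed exponents, but never on $\kappa$, $t$, $N$ or $L$. The pairing $\ip{f,g}=\int fg$ is bilinear. We allow paths $\psi\in L^2(I;E_\C)$ with values in the complexification of $E$. The operator $\T^\psi_I$ is an entire function of such a path, and the bounds we need for it are collected in Appendix \ref{app:complex}. The conservation law is the following.

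\begin{lemma}\label{lem:cons}
Let $\xi\in E$ and $g_s=e^{-\kappa(s-s_0)\Delta}\xi\in E$. If $\psi_s$ is a scalar multiple of $g_s$ for all $s$ in an interval, then $\ip{f_s,g_s}$ is constant on that interval.
\end{lemma}

\begin{proof}
We have $\frac{\dd}{\dd s}\ip{f,g}=\kappa\ip{f,\Delta g}+\ip{f,\{\psi,g\}}-\kappa\ip{f,\Delta g}=0$.
\end{proof}

To measure regularity in time, expand $w\in L^2(I;E_\C)$ in the sine basis of $I$, with frequencies $\pi j/|I|$. Let $\Lambda$ multiply the $j$-th coefficient by $(1+\pi^2j^2/|I|^2)^{1/2}$, and set $\norm w_\sigma:=\norm{\Lambda^\sigma w}_{L^2(I)}$. Thus $\norm\cdot_1$ is the norm of $H^1_0(I)$.

Let $\Xi$ be $\Lambda^{-2}$ applied to a real $E$-valued white noise on $I$, independent of $\psi$, and extend $\Xi$ by zero outside $I$. It is Gaussian with Cameron--Martin norm $\norm\cdot_2$, and $\E\norm\Xi_1^2\le C|I|$.

\begin{lemma}\label{lem:law}
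Let $\psi$ be the stationary solution of \eqref{eq:SDE} and let $|I|\ge1$. On any bounded interval containing $I$, the laws of $\psi+\varsigma\Xi$ and $\psi$ are at total variation distance at most $C\varsigma|I|^{1/2}$. Moreover $\E\norm\psi_{1/4}^2\le C|I|^3$.
\end{lemma}

\begin{proof}
Let $h$ be real with $\norm h_1\le1$. The process $\psi+h$ solves \eqref{eq:SDE} with the additional drift $\dot h+b(\psi)-b(\psi+h)$. By Girsanov's theorem and the moment bounds, its relative entropy with respect to $\psi$ is at most $C\norm h_1^2$. By Pinsker's inequality the total variation distance is at most $C\norm h_1$, which is trivially true for $\norm h_1>1$ as well. Average over $h=\varsigma\Xi$.

For the last claim, integrate by parts and use \eqref{eq:SDE}. The $j$-th sine coefficient of $\psi$ then has second moment at most $C|I|^3/j^2$.
\end{proof}

\subsection{From one complex path to typical real paths}

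The next proposition turns a lower bound at the far end of a complex deformation into a lower bound for most small smooth perturbations of its starting point.

\begin{proposition}\label{prop:transfer}
Let $a\ge1$ and $K=a+8$. Let $N$ be large, $\kappa\in[1/N,1]$, $1\le|I|\le N$ and $1\le A\le N^a$. Let $f,g\in L^2_0$ be real unit vectors and $F(\psi):=\ip{\T^\psi_If,g}$. Suppose that $z\mapsto\psi^z$ is a polynomial family of complex paths such that $\psi^0$ is real and
\begin{enumerate}[(a)]
\item $\norm{\psi^z-\psi^0}_{1/4}\le N^a$ for $|z|\le1$;
\item $|F(\psi^z)|\le e^A$ for $|z|\le2$;
\item $|F(\psi^1)|\ge e^{-A}$.
\end{enumerate}
Then
\[
\P\big(|F(\psi^0+N^{-K}\Xi)|\le\exp(-CA\log^2N)\big)\le1/N.
\]
\end{proposition}

\begin{proof}
Put $\varsigma=N^{-K}$ and $G(w)=F(\psi^0+w)$. Since $\psi^0$ is real, Lemma \ref{lem:energy} gives
\begin{equation}\label{eq:Gbound}
|G(w)|\le\exp(CN\norm w_0^2).
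\end{equation}

\textbf{(I) A nearby complex point.} By (a) and the Schwarz lemma, $\norm{\psi^z-\psi^0}_{1/4}\le1/N$ for $|z|\le N^{-a-1}$. Apply the three circles theorem to $F(\psi^z)$ with radii $N^{-a-1}$, $1$ and $2$. By (b) and (c) we obtain $w$ with
\[
\norm w_{1/4}\le1/N,\qquad|G(w)|\ge e^{-A'},\qquad A':=CA\log N\le N^{a+1}.
\]

\textbf{(II) A nearby smooth point.} Let $\bar G(w):=\E\,G(w+\varsigma\Xi)$. It satisfies \eqref{eq:Gbound} up to a constant factor and a change of $C$. If $\Xi'$ is an independent copy of $\Xi$, the law of $\Xi+i\Xi'$ is invariant under multiplication by $e^{i\theta}$. The mean value property therefore gives $G(w)=\E\,\bar G(w+i\varsigma\Xi')$.

The event $\varsigma\norm{\Xi'}_1>1/N$ has probability at most $2\exp(-cN^{2K-3})$, so its contribution is much smaller than $e^{-A'}$. Hence there is $w'$ with $\norm{w'}_{1/4}\le2/N$ and $|\bar G(w')|\ge e^{-A'}/2$.

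The function $\zeta\mapsto\bar G(\Lambda^\zeta w')$ is holomorphic and bounded by $C$ on the strip $-\frac74\le\operatorname{Re}\zeta\le\frac14$. On the left edge $\norm{\Lambda^\zeta w'}_2\le2/N$. The three lines theorem, evaluated at $\zeta=0$, yields a complex path $h$ with
\[
\norm h_2\le2/N,\qquad|\bar G(h)|\ge e^{-CA'}.
\]

\textbf{(III) The second moment.} Write $\bar G(zh)=\sum_nc_nz^n$. Since $|c_n|\le C2^{-n}$, some $n\le CA'$ satisfies $|c_n|\ge e^{-CA'}$. Regard $G=G(\varsigma\Xi)$ as a random variable. By the Cameron--Martin formula, $c_n=\E[G\,{:}X^n{:}]/n!$, where ${:}X^n{:}$ is the Wick power of a complex-valued Gaussian variable with $\E|X|^2=\norm h_2^2/\varsigma^2$. Thus $|c_n|\le\varsigma^{-n}\norm G_{L^2(\P)}$, and
\begin{equation}\label{eq:second}
\norm G_{L^2(\P)}\ge N^{-C_1A'}.
\end{equation}

\textbf{(IV) Typical values.} Let $G=\sum_nG_n$ be the Wiener chaos expansion. Mehler's formula continues analytically to
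\[
\sum_nR^nG_n=\E\big[G\big(\varsigma R\,\Xi+i\varsigma\sqrt{R^2-1}\,\Xi'\big)\,\big|\,\Xi\big].
\]
For $R=N^{a+6}$ we have $\varsigma R=N^{-2}$, so the right-hand side is bounded in $L^2(\P)$ by \eqref{eq:Gbound}. Therefore
\[
\norm{G-G_{\le d}}_{L^2(\P)}\le CN^{-(a+6)d}\qquad\text{for all }d.
\]
Take $d=\lceil(C_1+1)A'\rceil$. The Carbery--Wright inequality \cite[Theorem 8]{CW01} states that a real polynomial $p$ of degree at most $d$ in Gaussian variables satisfies
\[
\P\big(|p|\le\alpha^d\norm p_{L^2(\P)}\big)\le Cd\alpha,
\]
with a constant independent of the number of variables. With $\alpha=N^{-a-3}$ and \eqref{eq:second}, we get $|G_{\le d}|\ge2N^{-(a+4)d}$ outside an event of probability $CN^{-2}$. By Chebyshev's inequality, $|G-G_{\le d}|\le N^{-(a+4)d}$ outside an event of probability $CN^{-4}$. Since $d\le CA\log N$, the claim follows.
\end{proof}

\subsection{Proof of the lower bound on finite time intervals}

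\begin{proposition}\label{prop:finite}
Let $\varepsilon\in(0,\frac1{10}]$. For all $\kappa\in(0,1]$, $t\ge1$ and $N\ge t/\kappa$,
\[
\P\big(\norm{\T^\psi_{[0,t]}}\le\exp(-tN^{3\varepsilon})\big)\le C/N.
\]
Consequently,
\begin{equation}\label{eq:moment}
\big(\E\log^2\norm{\T^\psi_{[0,t]}}\big)^{1/2}\le Ct\,(t/\kappa)^{3\varepsilon}.
\end{equation}
\end{proposition}

We first recall some facts on signatures \cite[Chapters 7 and 10]{FV10}. Fix $m$ and a basis $(e_j)$ of $E$. The signature of a path $\psi$ is the collection of its iterated integrals
\[
\int_{s_1<\dots<s_k}\psi_{s_1}\otimes\dots\otimes\psi_{s_k}\,\dd s,\qquad k\le m.
\]
It lies in $\exp\mathfrak g$, where $\mathfrak g$ is the free $m$-step nilpotent Lie algebra over $E$, or its complexification. It is multiplicative under concatenation. Multiplying $\psi$ by $z$ acts on it by the dilation $\delta_z$, which multiplies terms of degree $k$ by $z^k$.

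Consider real or complex paths whose $L^1$-norms are at most a small number $\eta$. Their flow maps on $\tor^2$ depend Lipschitz continuously on the path in $L^1$. By Taylor expansion, two such paths with equal signatures have flow maps that differ by at most $C\eta^{m+1}$.

\begin{lemma}\label{lem:chow}
There are indices $j_1,\dots,j_M$ and real polynomials $a_1,\dots,a_M$ on $\mathfrak g$ such that
\[
\exp Y=\exp(a_1(Y)e_{j_1})\cdots\exp(a_M(Y)e_{j_M})\qquad\text{for all }Y\in\mathfrak g.
\]
\end{lemma}

\begin{proof}
Suppose such a product agrees with $\exp Y$ in all degrees below $k$. By the Campbell--Hausdorff formula, the discrepancy in degree $k$ has the form $\sum_\alpha c_\alpha(Y)[e_{\alpha_1},[\dots,e_{\alpha_k}]]$ with polynomials $c_\alpha$. For each $\alpha$, append the iterated group commutator of $\exp(c_\alpha(Y)e_{\alpha_1}),\exp e_{\alpha_2},\dots,\exp e_{\alpha_k}$. This removes the discrepancy in degree $k$ and does not change lower degrees.
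\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
We may assume that $N$ is large. By the moment bounds and Lemma \ref{lem:law}, outside an event of probability $C/N$ we have
\[
\sup_{[0,t]}|\psi|\le N^\varepsilon,\qquad\norm\psi_{1/4}\le N^2.
\]
Fix such a path and set $m=\lceil3/\varepsilon\rceil$ and $\eta=N^{-\varepsilon}$.

Cut $[0,t]$ into $n=\lceil tN^{2\varepsilon}\rceil$ equal segments. Split each segment into consecutive intervals $I_1,I_2,I_3$ with $|I_2|=N^{-3}$ and $|I_3|=N^{-2}$. Split $I_2$ into $M$ equal intervals $J_1,\dots,J_M$, with left endpoints $s_1,\dots,s_M$. Note that $\norm\psi_{L^1(I_1)}\le\eta$. The proof has three steps.

\medskip
\textbf{(I) The deformation.} On a given segment, let $S$ be the signature of $\psi/\eta$ on $I_1$. It lies in a fixed compact set. The element
\[
Y(z):=\log\big((\delta_{1-z^m}S)^{-1}S\big)
\]
is a polynomial in $z^m$ that vanishes at $z=0$. Hence $Y(z)=\delta_z\tilde Y(z)$, where $\tilde Y$ is a polynomial of bounded degree with bounded real coefficients. Put
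\[
\alpha_i(z):=\eta\,z\,a_i(\tilde Y(z)),
\]
so that $|\alpha_i(z)|\le C\eta$ for $|z|\le2$. Let $\bar\psi^z$ be the path that equals $(1-z^m)\psi$ on $I_1$ and $\alpha_i(z)e_{j_i}/|J_i|$ on $J_i$. By Lemma \ref{lem:chow},
\begin{equation}\label{eq:sig}
\bar\psi^z\text{ and }\psi|_{I_1}\text{ have the same signature for every }z\in\C.
\end{equation}

In step (II) we will choose vectors $\xi_i\in E$ with $|\xi_i-\alpha_i(1)e_{j_i}|=N^{-3}$. On the segment, define
\[
\psi^z_s:=(1-z^m)\psi_s+\sum_{i=1}^M\frac{\mathbf 1_{J_i}(s)}{|J_i|}\Big[\alpha_i(z)e_{j_i}+z\big(e^{-\kappa(s-s_i)\Delta}\xi_i-\alpha_i(1)e_{j_i}\big)\Big].
\]
Doing this on every segment gives a polynomial family on $[0,t]$ with $\psi^0=\psi$. For $|z|\le1$, the pulses together have total variation at most $N^5$. Bounding their sine coefficients by the total variation gives $\norm{\psi^z-\psi}_{1/4}\le N^7$.

\medskip
\textbf{(II) A lower bound at $z=1$.} The path $\psi^1$ is real. It equals $e^{-\kappa(s-s_i)\Delta}\xi_i/|J_i|$ on $J_i$ and vanishes outside the pulses. Let $f_s$ solve \eqref{eq:scalar} with this path, starting from a unit vector $f_0\in E$. We choose the $\xi_i$ in chronological order, setting
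\[
\xi_i=\alpha_i(1)e_{j_i}\pm N^{-3}\,\frac{\Pi f_{s_i}}{|\Pi f_{s_i}|}.
\]
For one of the two signs, $|\ip{f_{s_i},\xi_i}|\ge N^{-3}|\Pi f_{s_i}|$. We have $|e^{-\kappa|J_i|\Delta}\xi_i|\le1$, so Lemma \ref{lem:cons} shows that the pulse reduces $|\Pi f|$ by at most the factor $N^{-3}$. Between pulses, $f$ solves the heat equation and $|\Pi f|$ decays at a bounded rate. Altogether,
\[
|\Pi\T^{\psi^1}_{[0,t]}f_0|\ge N^{-3Mn}e^{-Ct}.
\]

\medskip
\textbf{(III) An upper bound for $|z|\le2$.} On $I_1\cup I_2$ we have $\norm{\psi^z}_{L^1}\le C\eta$ and $\norm{\psi^z-\bar\psi^z}_{L^1}\le CN^{\varepsilon-3}$. By \eqref{eq:sig}, the complex flow map of $\psi^z$ over $I_1\cup I_2$ differs from the \emph{real} flow map of $\psi|_{I_1}$ by at most
\[
C\eta^{m+1}+CN^{\varepsilon-3}\le N^{-2}=:\varrho.
\]
Lemma \ref{lem:gauge} gives $\norm{e^{-4\varrho|\nabla|}\T^{\psi^z}_{I_1\cup I_2}}\le2$. On $I_3$, Lemma \ref{lem:energy} gives
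\[
\norm{\T^{\psi^z}_{I_3}e^{4\varrho|\nabla|}}\le\exp\big(CN(N^{-2}+N^{2\varepsilon-2})\big)\le C.
\]
Multiplying over the segments, $\norm{\T^{\psi^z}_{[0,t]}}\le C^n$.

\medskip
We now apply Proposition \ref{prop:transfer} with $a=7$, $A=CtN^{2\varepsilon}\log N$, $f=f_0$, and $g$ the unit vector in the direction of $\Pi\T^{\psi^1}_{[0,t]}f_0$. For the fixed path $\psi$, it shows that
\[
\norm{\T^{\psi+N^{-K}\Xi}_{[0,t]}}>\exp(-tN^{3\varepsilon})
\]
with probability at least $1-1/N$. Averaging over $\psi$ and using Lemma \ref{lem:law} proves the first claim. Integrating this tail bound over $N\ge t/\kappa$ gives \eqref{eq:moment}, because $6\varepsilon<1$.
\end{proof}

\subsection{Passage to infinite time}

Estimate \eqref{eq:moment} loses a small power of $t$. To remove this loss, we show that two long time intervals can be joined at a cost much smaller than their length.

\begin{lemma}\label{lem:join}
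Let $L\ge1/\kappa$ be large. Let $f,g\in L^2_0$ be real unit vectors with $\norm{e^{|\nabla|}f},\norm{e^{|\nabla|}g}\le e^L$. There is a complex path $h$ on $[0,1]$ with $\norm h_{1/4}\le1$ and
\[
|\ip{\T^h_{[0,1]}f,g}|\ge\exp(-L^{10}).
\]
\end{lemma}

\begin{proof}
Put $\tilde f=e^{\kappa\Delta/2}f$ and $\tilde g=e^{\kappa\Delta/2}g$. The modes $|k|>2L$ of $f$ and $g$ have norm at most $e^{-L}$, so $\norm{\tilde f},\norm{\tilde g}\ge\frac12e^{-2L^2}$.

Let $D_q=q^\perp\cdot\nabla$. Any two of the three operators with $q\in\{(1,0),(0,1),(1,1)\}$ control the gradient. Hence one choice of $q$ gives both $\norm{D_q\tilde f}\ge c\norm{\tilde f}$ and $\norm{D_q\tilde g}\ge c\norm{\tilde g}$.

Let $P$ and $P'$ be the truncations of $D_q\tilde f$ and $D_q\tilde g$ to frequencies at most $n:=L^3$. Since $\kappa n^2\ge L^5$, the truncation errors are at most $e^{-L^4}$. The Mahler measure $\mathsf M(P)=\exp\int\log|P|$ is multiplicative, and $\mathsf M(P)\le\norm P\le e^{Cn}\mathsf M(P)$ for trigonometric polynomials of degree at most $n$ \cite{Mah62}. Thus $\norm{PP'}\ge e^{-Cn}$. Consequently there is $l\in\Z^2$ with $|l|\le2n$ and
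\begin{equation}\label{eq:coef}
\Big|\int e^{il\cdot x}\,D_q\tilde f\;D_q\tilde g\Big|\ge e^{-Cn}.
\end{equation}

Let $B_p=\{e^{ip\cdot x},\,\cdot\,\}$. Integration by parts gives
\[
\ip{B_{l-q}B_q\tilde f,\tilde g}+\ip{B_{l+q}B_{-q}\tilde f,\tilde g}=-2\int e^{il\cdot x}\,D_q\tilde f\;D_q\tilde g .
\]
Moreover $[B_k,B_p]=-(k^\perp\cdot p)B_{k+p}$. Every $p\ne0$ can be reached from a unit vector in at most $C|p|$ unit steps, none of them parallel to the current position. So $B_p$ is a linear combination of words of length at most $C|p|$ in the operators $\{\phi_j,\cdot\}$, with coefficients of total size at most $C^{|p|}$. By \eqref{eq:coef}, there are $r\le Cn$ and $\varphi_1,\dots,\varphi_r\in\{\phi_1,\dots,\phi_4\}$ such that $V_i=\{\varphi_i,\cdot\}$ satisfy
\[
|\ip{V_r\cdots V_1\tilde f,\tilde g}|\ge e^{-Cn}.
\]

This number is the value at $s_1=\dots=s_r=\frac12$ of
\[
\mathsf k(s):=\ip{e^{\kappa(1-s_r)\Delta}V_r\cdots e^{\kappa(s_2-s_1)\Delta}V_1e^{\kappa s_1\Delta}f,\,g},\qquad s_1\le\dots\le s_r.
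\]
Each $V_i$ maps $H^{j+1}$ to $H^j$ with norm at most $C^{j+1}$, and $\norm f_{H^{r+2}}\le C^r(r+2)!\,e^L$. Hence $\mathsf k$ has Lipschitz constant at most $e^{Cn^2}$.

Let $\chi_1,\dots,\chi_r$ be the indicator functions of consecutive intervals of length $e^{-C'n^2}$, starting at $\frac12$ and normalized to have integral one. Put $h_z=\sum_iz_i\chi_i\varphi_i$. By Duhamel's formula,
\[
\partial_{z_1}\cdots\partial_{z_r}\ip{\T^{h_z}_{[0,1]}f,g}\Big|_{z=0}=(-1)^r\int\mathsf k(s)\prod_i\chi_i(s_i)\,\dd s.
\]
For large $C'$ this has modulus at least $e^{-Cn}/2$. On a polydisc of radius $e^{-C''n^2}$ we have $\norm{h_z}_{1/4}\le1$. By Cauchy's estimate, the supremum of $|\ip{\T^{h_z}_{[0,1]}f,g}|$ over this polydisc is at least $e^{-Cn^3}\ge\exp(-L^{10})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Let $R_I:=-\log\norm{\T^\psi_I}\ge0$, which increases with $I$, and let $\Gamma(t):=\E R_{[0,t]}$. Put $\theta=1/100$ and take $\varepsilon\le\theta/24$. Let $t\ge\kappa^{-1/\theta}$ be a large integer. By \eqref{eq:moment},
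\begin{equation}\label{eq:R}
\big(\E R_{[0,t']}^2\big)^{1/2}\le Ct^{1+\theta/4}\qquad\text{for }1\le t'\le3t.
\end{equation}
By the pigeonhole principle, there is an integer $s\in(t-t^{1-\theta},t]$ with $\Gamma(s)-\Gamma(s-1)\le Ct^{2\theta}$. We claim that
\begin{equation}\label{eq:double}
\Gamma(2s+1)\le2\Gamma(t)+Ct^{1-\theta/4}.
\end{equation}

Write $\T_1$, $\T_2$, $\T_3$ for the solution operators on $[0,s]$, $[s,s+1]$, $[s+1,2s+1]$. Let $f$ be a top left singular vector of $\T_1$ and $g$ a top right singular vector of $\T_3$. Then
\begin{equation}\label{eq:product}
\norm{\T_3\T_2\T_1}\ge\norm{\T_3}\,\norm{\T_1}\,|\ip{\T_2f,g}|.
\end{equation}
Since $f=\T_1v/\norm{\T_1}$ for a unit vector $v$, Lemma \ref{lem:energy} on $[s-1,s]$ gives
\[
\log\norm{e^{|\nabla|}f}\le R_{[0,s]}-R_{[0,s-1]}+C\kappa^{-1}\big(1+\norm\psi_{L^2[s-1,s]}^2\big).
\]
The right-hand side has expectation at most $Ct^{2\theta}$. The adjoint of $\T_3$ solves \eqref{eq:scalar} for the reversed path $-\psi$, so by stationarity the same holds for $g$.

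Set $L=t^{4\theta}$. Outside an event of probability $Ct^{-\theta}$, the vectors $f,g$ satisfy the assumptions of Lemma \ref{lem:join}, and $\norm\psi_{1/4}\le L$ on $[s,s+1]$. Fix such a path and let $h$ be given by that lemma. By Lemma \ref{lem:energy}, the family $\psi^z=(1-z)\psi+zh$ on $[s,s+1]$ satisfies the assumptions of Proposition \ref{prop:transfer} with $N=L$ and $A=L^{10}$. So after adding $L^{-K}\Xi$ on $[s,s+1]$, we have $|\ip{\T_2f,g}|\ge\exp(-L^{11})$ with probability at least $1-1/L$.

This perturbation does not change $\T_1$ or $\T_3$. By \eqref{eq:product} and Lemma \ref{lem:law}, and since $L^{11}\le t^{1/2}$,
\[
\P\big(R_{[0,2s+1]}>R_{[0,s]}+R_{[s+1,2s+1]}+t^{1/2}\big)\le Ct^{-\theta}.
\]
On the exceptional event we use \eqref{eq:R} and the Cauchy--Schwarz inequality. This proves \eqref{eq:double}.

Start from $t_0=\lceil C\kappa^{-1/\theta}\rceil$ and define $t_{j+1}=2s+1$, with $s$ chosen as above for $t=t_j$. Then $t_{j+1}\ge2t_j(1-t_j^{-\theta})\ge\frac32t_j$, and \eqref{eq:double} gives
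\[
\frac{\Gamma(t_{j+1})}{t_{j+1}}\le(1+Ct_j^{-\theta})\frac{\Gamma(t_j)}{t_j}+Ct_j^{-\theta/4}.
\]
The errors are summable. By \eqref{eq:lambda} and \eqref{eq:moment},
\[
-\lambda^\kappa\le C\Big(1+\frac{\Gamma(t_0)}{t_0}\Big)\le C(t_0/\kappa)^{3\varepsilon}\le C\kappa^{-303\varepsilon}.
\]
As $\varepsilon$ is arbitrarily small, the proof is complete.
\end{proof}

\subsection{Kick-forced model}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:kick}]
Let $Z_t=\ip{f_t,\psi_t}$. Since $\psi_0$ is a non-degenerate Gaussian element of $E_1$, we have $Z_0\ne0$ almost surely. Between kicks $\Delta\psi=-\psi$ and $\dot\psi=-\nu\psi$, so the computation of Lemma \ref{lem:cons} gives $\dot Z=-(\nu+\kappa)Z$.

A kick adds $\ip{f_{n\tau},\xi_n}$ to $Z$. Given the past, it therefore multiplies $Z$ by $1+\sigma X$, where $X$ is a standard Gaussian and $\sigma\ge0$ is determined by the past. For every $\sigma$,
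\[
\P(|1+\sigma X|\le x)\le x,\qquad0\le x<1.
\]
For $x\le\frac12$ this holds because the density of $1+\sigma X$ on $[-\frac12,\frac12]$ is at most $2/\sqrt{2\pi e}<\frac12$. For $x>\frac12$ it holds because the event forces $X<0$.

Thus the negative part of $\log|1+\sigma X|$ is conditionally dominated by an exponential variable of mean one. By the law of large numbers for martingale differences,
\[
\liminf_{n\to\infty}\frac1n\log|Z_{n\tau}|\ge-(\nu+\kappa)\tau-1.
\]
Finally, $|\Pi f_{n\tau}|\ge|Z_{n\tau}|/|\psi_{n\tau}|$, and $\log^+|\psi_{n\tau}|=o(n)$ almost surely.
\end{proof}

\appendix

\section{The upper bound on the dissipation rate}\label{app:upper}

We prove Theorem \ref{thm:main} (ii) and the upper bound in Theorem \ref{thm:kick}. Divide time into blocks, of length $1$ in the first case and of length $2\tau$ in the second. Given the values of $\psi$ at the endpoints of all blocks, the blocks are independent.

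For one block with solution operator $\T$, let $U^\kappa K=\T K\T^*$ act on Hilbert--Schmidt operators on $L^2_0$. In terms of kernels, $U^\kappa$ is the advection-diffusion operator on $\tor^2\times\tor^2$ with the same velocity in both factors. Put
\[
\rho(\kappa):=\norm{\E[U^\kappa\mid\text{endpoints}]}\le1.
\]
By Nash's inequality, $\norm\T_{\mathrm{HS}}\le C(\kappa)$ for every real path. Use this for the first and the last of $n$ blocks. The conditional expectation of the squared Hilbert--Schmidt norm of the product is then at most $C(\kappa)^2$ times the product of the $\rho(\kappa)$ of the inner blocks. By Jensen's inequality, $\lambda^\kappa\le c\,\E\log\rho(\kappa)$. By Fatou's lemma, it suffices to show that $\limsup_{\kappa\to0}\rho(\kappa)<1$ for almost all endpoints.

Fix the endpoints and suppose that $\rho(\kappa_j)\to1$ with $\kappa_j\to0$. Then there are unit vectors $K_j,K_j'$ with $\E\norm{U^{\kappa_j}K_j-K_j'}^2\to0$. Along a subsequence the convergence holds almost surely.

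We may replace $U^{\kappa_j}$ by $U^0$. Indeed, let $K(s)$ be the diffusive evolution of $K$, and let
\[
D=\norm K^2-\norm{U^\kappa K}^2=2\kappa\int\norm{\nabla K(s)}^2\,\dd s.
\]
Choose a time at which $\kappa\norm{\nabla K(s)}^2\le CD$, and let $K^0(s)$ be the solution without diffusion that agrees with $K(s)$ at that time. Then $\kappa\norm{\nabla K^0}^2\le C_\psi D$ on the block, and
\[
\Big|\frac{\dd}{\dd s}\norm{K-K^0}^2\Big|\le2\kappa\norm{\nabla K}\big(\norm{\nabla K}+\norm{\nabla K^0}\big).
\]
Integrating to both ends of the block gives $\norm{U^\kappa K-U^0K}^2\le C_\psi D$. For $K=K_j$ we have $D\to0$.

It follows that $K_j'$ is asymptotically invariant in $L^2$ under $\Psi\times\Psi$, where $\Psi=\Phi'\circ\Phi^{-1}$, for almost every pair $\Phi,\Phi'$ of flow maps of the block. The $C^1$-closure of these maps $\Psi$ contains the flows of $\phi_1,\dots,\phi_4$. For \eqref{eq:SDE}, this is because the conditioned path is equivalent in law to a Brownian bridge, which has full support in $L^1$. For kicks, it is because $\psi$ after the middle kick is conditionally a non-degenerate Gaussian.

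Any weak limit $K$ of $K_j'$ therefore commutes with the four shear flows. If $K\neq0$, then $K^*K$ has a finite-dimensional invariant eigenspace. Every eigenfunction of a horizontal shear flow is independent of $x_1$, and every eigenfunction of a vertical one is independent of $x_2$. So this eigenspace is trivial, and $K_j'\rightharpoonup0$.

A subsequence of $K_j'$ now has a microlocal defect measure \cite{Ger91}. It is a probability measure on the points $(x,y,\xi,\zeta)\in\tor^4\times S^3$, and it is invariant under the normalized cotangent lifts of the four flows. The shear with velocity $(\sin x_2,0)$ fixes $x_2$ and $y_2$ and maps the covector to
\[
(\xi_1,\ \xi_2-t\,\xi_1\cos x_2,\ \zeta_1,\ \zeta_2-t\,\zeta_1\cos y_2).
\]
After normalization, such a point is recurrent only if $\xi_1\cos x_2=\zeta_1\cos y_2=0$. By the Poincar\'e recurrence theorem this holds almost everywhere. The other horizontal shear gives $\xi_1\sin x_2=\zeta_1\sin y_2=0$, hence $\xi_1=\zeta_1=0$. The vertical shears give $\xi_2=\zeta_2=0$. This contradicts $(\xi,\zeta)\in S^3$. \qed

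\section{Estimates for complex stream functions}\label{app:complex}

\begin{lemma}\label{lem:energy}
For $\psi\in L^2(I;E_\C)$ we have $\norm{\T^\psi_I}\le\exp\big(C\kappa^{-1}\norm{\operatorname{Im}\psi}_{L^2(I)}^2\big)$. If $|r_0|,|r_1|\le R$, then
\[
\norm{e^{r_1|\nabla|}\,\T^\psi_I\,e^{-r_0|\nabla|}}\le\exp\Big(\frac{C_R}\kappa\Big(\frac{(r_1-r_0)^2}{|I|}+\norm\psi^2_{L^2(I)}\Big)\Big).
\]
\end{lemma}

\begin{proof}
Let $r(s)$ interpolate linearly between $r_0$ and $r_1$, and put $y=e^{r(s)|\nabla|}f_s$. Since $\psi$ has bounded Fourier support, $\norm{e^{r|\nabla|}\{\psi,e^{-r|\nabla|}y\}}\le C_R|\psi|\norm{\nabla y}$. Hence
\[
\frac12\frac{\dd}{\dd s}\norm y^2\le-\kappa\norm{\nabla y}^2+(|r'|+C_R|\psi|)\norm{\nabla y}\norm y\le\frac{(|r'|+C_R|\psi|)^2}{4\kappa}\norm y^2.
\]
If $r\equiv0$, the real part of $\psi$ drops out of the energy identity.
\end{proof}

The next bound does not involve $\kappa$. This is what allows the large deformation in Proposition \ref{prop:finite}.

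\begin{lemma}\label{lem:gauge}
There is $c_0>0$ with the following property. Let $\psi\in L^2(I;E_\C)$ with $\norm\psi_{L^1(I)}\le c_0$, and let $\Phi$ be the complex flow map of $\nabla^\perp\psi$ over $I$. Suppose that $|\Phi-\Psi|\le\varrho$ on $\tor^2$ for a real area-preserving diffeomorphism $\Psi$. Then
\[
\norm{e^{-4\varrho|\nabla|}\T^\psi_I}\le2.
\]
\end{lemma}

\begin{proof}
Let the initial condition $f$ and the test function $g$ be trigonometric polynomials. By Lemma \ref{lem:energy}, the solution $f_s$ is entire in $x$. For small $c_0$, the complex flow $\Phi_s$ exists on $\tor^2$ and is $C^1$-close to the identity, with $\det\mathrm D\Phi_s=1$.

The function $\tilde f_s=f_s\circ\Phi_s$ on $\tor^2$ solves
\[
\partial_s\tilde f=\kappa\operatorname{div}(\mathsf a\nabla\tilde f),\qquad\mathsf a=(\mathrm D\Phi_s)^{-1}(\mathrm D\Phi_s)^{-\top}.
\]
Since $|\mathsf a-\mathrm{Id}|\le\frac12$, the norm $\norm{\tilde f_s}$ does not increase. By Cauchy's theorem we may move the integration from $\tor^2$ to $\Phi(\tor^2)$, which gives
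\[
|\ip{\T^\psi_If,g}|=\Big|\int_{\tor^2}(\T^\psi_If)\circ\Phi\;\;g\circ\Phi\Big|\le\norm f\,\norm{g\circ\Phi}.
\]
Expand $g\circ\Phi$ in a Taylor series around $\Psi$, and use that $\Psi$ preserves area:
\[
\norm{g\circ\Phi}\le\sum_{j\ge0}\frac{(2\varrho)^j}{j!}\norm{|\nabla|^jg}\le\sum_{j\ge0}2^{-j}\norm{e^{4\varrho|\nabla|}g}=2\norm{e^{4\varrho|\nabla|}g}.\qedhere
\]
\end{proof}

\end{document}
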